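# The Cox–Voinov–Tanner law for the no-slip thin-film equation with thermal noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** A viscous drop that adheres to its substrate cannot advance its contact line at finite dissipation unless some microscopic effect intervenes. We show that thermal fluctuations are such an effect. We consider the thin-film equation with cubic mobility, driven by space-time white noise at inverse temperature $\beta$, with or without a short-range wall potential.

We prove that as $\beta\to\infty$, on the time scale $\log\beta$, a drop resting on a layer of thermal thickness spreads according to the Cox–Voinov law $3\dot R=\bar\theta^3-\theta_e^3$, where $\bar\theta$ is the apparent contact angle. The equilibrium angle $\theta_e$ is renormalized by the fluctuations at leading order: it is determined by the bottom of the spectrum of a Schrödinger operator. For pure capillarity $\theta_e=0$, and we obtain Tanner's law with its exact constant. We also identify the slope of the film at all heights between the thermal and the macroscopic scale.

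## 1. Introduction

A drop on a flat solid spreads because this lowers its surface energy. Near the contact line the liquid forms a wedge, and under the no-slip condition the dissipation in a moving wedge diverges logarithmically at the tip [17]. If some mechanism cuts off the divergence at a length $\ell\ll1$, matched asymptotics predict that the contact line moves with speed $(\bar\theta^3-\theta_e^3)/(3\log\frac1\ell)$. This is the law of Voinov [21] and Cox [4], and of Tanner [20] if $\theta_e=0$. The mechanisms usually invoked are slip and long-range molecular forces.

We invoke neither, and study instead the thin-film equation with thermal noise,
$$\partial_th+\partial_x\Big(h^3\,\partial_x\big(\partial_x^2h-\beta W'(\beta h)\big)\Big)=\sqrt{2/\beta}\;\partial_x\big(h^{3/2}\xi\big).\tag{1.1}$$
Here $\xi$ is space-time white noise and $W$ is a bounded potential of finite range. The case $W=0$ is the equation of Gess, Gvalani, Kunick and Otto [9]. In equilibrium the film looks locally like a Brownian path of variance $1/\beta$, so a wedge of slope one disappears in the thermal roughness at distance $1/\beta$ from its tip. One may therefore hope that (1.1) obeys the Cox–Voinov law with $\ell=1/\beta$. Our main result, Theorem 4.1, confirms this for advancing contact lines.

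There are three obstacles. First, (1.1) is a singular SPDE whose solutions have infinite energy, so we work with the free energy of the law and its dissipation. Second, without noise a wedge that runs into the substrate is pinned and dissipates nothing. We must show that the fluctuations unpin it as soon as its slope exceeds $\theta_e$, although the mobility degenerates there. Third, there is no comparison principle, and nothing prevents a priori that satellite droplets of any size form ahead of the wedge.

Our strategy is to add a fictitious wetting energy, which is spread over all logarithmic scales and makes the predicted drop an equilibrium. We then show that the excess of the modified free energy stays small. This is an instance of Yau's relative entropy method [22], and controlling local behavior by the entropy dissipation goes back to Guo, Papanicolaou and Varadhan [15]. Delgadino and Mellet [6] measure the wetted region by a logarithmic function of the height; we use a logarithmic function of the mass. The second vector field in Section 6 is an adapted variation in the manner of Bismut [1].

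## 2. State of the art

Equation (1.1) was proposed in [5] and [14]. In [5], simulations and a scaling argument suggest that noise changes Tanner's exponent once it dominates the dynamics. We treat the opposite regime of low temperature.

In [9] the equation is formulated as a Fokker–Planck equation, reversible with respect to a Gibbs measure, and is discretized consistently. The stochastic estimates for a renormalized equation with non-degenerate mobility are proved in [16]. Gess, Otto and Sauerbrey [10] construct the diffusion process with degenerate mobility, on an interval, by Dirichlet forms. These works do not address the motion of a contact line, and we know of no earlier derivation of a contact-line law for (1.1).

For the deterministic equation with slip, Giacomelli and Otto [12] bound the spreading rate from both sides up to constants. The Cox–Voinov asymptotics of travelling waves are established in [11] and [13], and fronts without slip but with a repulsive potential are constructed in [7]. For vanishing slip, Delgadino and Mellet [6] prove a Lipschitz estimate and show that the apparent support grows at least at Tanner's rate. They obtain equality under additional hypotheses. Other regimes are studied formally in [18].

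The description of wetting in $1+1$ dimensions by a Schrödinger operator is classical [3]. Large deviations for such models are studied in [2].

## 3. The thin-film equation with thermal noise

### 3.1. Gibbs measure and Fokker–Planck equation

Let $\mathbb T=\mathbb R/\mathbb Z$ and $\mathcal M=\{h\in C(\mathbb T):h>0,\ \int h=1\}$, equipped with the supremum norm. Let $W\in C^1([0,\infty))$ have bounded support. We write $\Lambda=\log\beta$, and $o(1)$ refers to $\beta\to\infty$.

Let $\mu$ be the law of $1+\beta^{-1/2}(\mathsf B-\int\mathsf B)$, where $\mathsf B$ is a standard Brownian bridge. The Gibbs measure is
$$d\nu=\mathcal Z^{-1}\,1_{\mathcal M}\,e^{-\beta\int W(\beta h)\,dx}\,d\mu .$$
For cylinder functions set $\nabla F=\partial_x\frac{\delta F}{\delta h}$, $\Gamma(F,G)=\int h^3\,\nabla F\,\nabla G\,dx$ and $\Gamma(F)=\Gamma(F,F)$. The form $\beta^{-1}\int\Gamma\,d\nu$ is closable; we recall the reason in Section 5. As in [9] and [10], the law at time $t$ of the solution of (1.1) is by definition $f_t\nu$, where $f_t$ evolves under the semigroup of the closure:
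$$\frac d{dt}\int Ff_t\,d\nu=-\frac1\beta\int\Gamma(F,f_t)\,d\nu .$$
We write $\mathbb E_f$ and $\mathbb P_f$ for expectation and probability under $f\nu$.

### 3.2. Free energy and dissipation

Define the angle $\theta_e\ge0$ by
$$-\tfrac12\theta_e^2=\inf\operatorname{spec}\Big(-\tfrac12\tfrac{d^2}{dz^2}+W\Big)\quad\text{on }(0,\infty)\text{ with Dirichlet condition at }0.\tag{3.1}$$
The free energy and the dissipation of a probability density $f$ are
$$\mathcal F(f)=\frac1\beta\int f\log f\,d\nu-\frac1\beta\log\mathcal Z+\frac{\theta_e^2}2,\qquad \mathcal I(f)=\frac1{\beta^2}\int\frac{\Gamma(f)}f\,d\nu .$$
If $f_0$ is bounded above and away from zero, so is $f_t$. In this case, for $F$ in the domain of the form,
$$\frac d{dt}\mathcal F(f_t)=-\mathcal I(f_t),\qquad \frac d{dt}\mathbb E_{f_t}F\le\frac12\mathcal I(f_t)+\frac12\mathbb E_{f_t}\Gamma(F).\tag{3.2}$$

The macroscopic energy of a profile $u\ge0$ of mass one is
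$$E(u)=\frac12\int(\partial_xu)^2+\frac{\theta_e^2}2\,|\{u>0\}| .$$
The following lemma is proved in the appendix. We denote by $[h]$ the Hölder seminorm of exponent $1/4$.

**Lemma 3.1.** *There are functions $\Psi=\Psi_\beta\ge0$ on $\mathcal M$ with the following properties.*

*(a) Uniformly in $f$, we have $\mathbb E_f\Psi\le\mathcal F(f)+o(1)$ and $\mathbb E_f[h]^2\le C(1+\mathcal F(f))$.*

*(b) If $\beta_n\to\infty$ and $\Psi(h_n)$ is bounded, then a subsequence of $h_n$ converges uniformly to some $u$ with $E(u)\le\liminf\Psi(h_n)$.*

## 4. The spreading law

The parabolic cap of half-width $R<1/2$, its contact angle and its energy are
$$\bar h_R(x)=\frac3{4R}\Big(1-\frac{x^2}{R^2}\Big)_+,\qquad\bar\theta(R)=\frac3{2R^2},\qquad E(\bar h_R)=\frac3{4R^3}+\theta_e^2R .$$

To speak of slopes of a rough function we use chords. Given $x_0$, let $x_1$ be the first point to its right with $h(x_1)=h(x_0)/2$. We call $[x_0,x_1]$ a *descent* to the right from height $h(x_0)$, and $h(x_0)/(2|x_1-x_0|)$ its *slope*. Descents to the left are defined in the same way.

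**Theorem 4.1.** *Let $R_0\in(0,\frac12)$ with $\bar\theta(R_0)>\theta_e$. Let $R(\tau)$ solve*
$$\dot R=\tfrac13\big(\bar\theta(R)^3-\theta_e^3\big),\qquad R(0)=R_0,$$
*and let $T$ be such that $R(T)<\frac12$. Suppose that the initial densities $f_0=f_0^\beta$ satisfy*
$$\mathcal F(f_0)\le E(\bar h_{R_0})+o(1),\qquad \mathbb E_{f_0}\int_{R_0<|x|\le1/2}h\,dx\le\beta^{-1+o(1)}.\tag{4.1}$$
*Then the following holds as $\beta\to\infty$.*

*(i) For every $\varepsilon>0$,*
$$\sup_{\tau\le T}\ \mathbb P_{f_{\tau\log\beta}}\big(\|h-\bar h_{R(\tau)}\|_\infty>\varepsilon\big)\to0 .$$

*(ii) Let $0<s'<s<1$. The largest slope of a descent to the right (or to the left) from a height in $[\beta^{s'-1},\beta^{s-1}]$ converges, in probability under $T^{-1}d\tau\,f_{\tau\log\beta}\,d\nu$, to*
$$\theta(\tau,s)=\big(\theta_e^3+3\dot R(\tau)\,s\big)^{1/3}.$$

*The hypotheses (4.1) are satisfied by the Gibbs measure conditioned on $\int_{R_0<|x|\le1/2}h\le n_\beta/\beta$, whenever $n_\beta\to\infty$ and $n_\beta=\beta^{o(1)}$.*

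**Remark 4.2.** If $W=0$, then $\theta_e=0$ and $R^7=R_0^7+\frac{63}8\tau$, which is Tanner's law. By Hardy's inequality the same holds for every $W(z)\ge-1/(8z^2)$. Such a substrate may be attractive, with Young angle $\sqrt{-2\min W}>0$ in the absence of noise, and still the drop spreads as in complete wetting. More generally, the fluctuations strictly reduce every positive Young angle.

**Remark 4.3.** Hypothesis (4.1) imposes no pointwise lower bound on the film. Its analogue without noise would admit $\bar h_{R_0}$ itself, which is a stationary solution of the no-slip equation. On the other hand, we do not treat a completely dry substrate, which has infinite free energy. Nor do we treat receding contact lines or initial shapes that are not parabolic.

For the proof we fix $N=N_\beta$ such that $N\ge e^{\sqrt\Lambda}$, $\log N=o(\Lambda)$, and the expectation in (4.1) is $o(N/\beta)$. We set
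$$H=N^2/\beta,\qquad\mathcal R=\{h\in\mathcal M:[h]\le\beta^{10}\}.$$
Thus $H$ exceeds the thermal length by more than any power of $\Lambda$. Constants may depend on $W$, $R_0$ and $T$, and $\beta$ is always large. In Sections 5 and 6, $f$ is any density in the domain of the form that is bounded above and away from zero.

## 5. Testing the dissipation

A *test flux* is a finite sum $w=\sum_jc_j(h)w_j$ of the following kind. The $w_j\in C^1(\mathbb T)$ are piecewise quadratic, and the $c_j$ are bounded and Lipschitz on $\mathcal M$. Moreover, whenever $c_j(h)\ne0$, the film $h$ exceeds a fixed positive constant on $\operatorname{supp}w_j$.

The flux moves the film in the direction $V=-\partial_xw=\sum_jc_je_j$, where $e_j=-w_j'$. We define
$$\operatorname{div}w=\frac1\beta\sum_j\partial_{e_j}c_j-\int\partial_xV\,dh-\int\beta W'(\beta h)\,V\,dx,\qquad\|w\|_h^2=\int\frac{w^2}{h^3}\,dx .$$
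We call the three terms of the divergence the *trace*, the *capillary term* and the *wall term*. The capillary term is a finite sum of increments of $h$.

Let $F$ be a cylinder function. We integrate by parts along the lines $h+\mathbb Re_j$. No boundary terms appear, by the condition on the supports, and we get
$$\int\!\!\int w\,\nabla F\,dx\,d\nu=-\beta\int F\operatorname{div}w\,d\nu .$$
This identity shows that the form is closable, and it extends to the closure. With $F=f$ and Young's inequality it gives
$$\mathcal I(f)\ge\mathbb E_f\big[2\operatorname{div}w-\|w\|_h^2\big].\tag{5.1}$$

The best flux depends on $h$. The next lemma allows us to select it from a large family.

**Lemma 5.1.** *Let $G_1,\dots,G_n\ge0$ be bounded Lipschitz functions, and let $w^1,\dots,w^n$ be sums as above that satisfy the support condition on $\{G_i>0\}$. Let $\eta>0$ and $\log n\le\Lambda^3$. Suppose that on $\{G_i>0\}$*
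$$2\operatorname{div}w^i-\|w^i\|_h^2\ge G_i-r_i,\qquad\|V^i\|_\infty\max_j\operatorname{Lip}(G_j)\le\beta\eta^2\Lambda^{-5},$$
*with $r_i\ge0$. Then $G=\max_iG_i$ satisfies*
$$\mathbb E_f\big[G\,1_{G\ge2\eta}\big]\le(1+o(1))\Big(\mathcal I(f)+\sum_i\mathbb E_fr_i\Big)+\eta e^{-\Lambda^2}.$$

*Proof.* Put $q=\Lambda^4$ and $\pi_i=G_i^q/(\eta^q+\sum_jG_j^q)$, and apply (5.1) to $w=\sum\pi_iw^i$. By convexity, $\|w\|_h^2\le\sum\pi_i\|w^i\|_h^2$. The trace contains the additional term $\beta^{-1}\sum_i\partial_{V^i}\pi_i$. Its modulus is at most
$$\frac{2\eta^2}\Lambda\sum_i\frac{\pi_i}{G_i}\le\frac8\Lambda\sum_i\pi_iG_i+\eta\,n\,2^{-q},$$
as one sees by distinguishing $G_i\ge\eta/2$ and $G_i<\eta/2$. Finally, on $\{G\ge2\eta\}$ the indices with $G_i\ge(1-\Lambda^{-1/2})G$ carry total weight $1-o(1)$. $\square$

Let $\mathcal W$ be the set of piecewise quadratic $w\in C^1(\mathbb T)$ with at most $\Lambda$ knots, $|w|+|w'|\le\Lambda$ and $|w''|\le\Lambda/H$. For $w\in\mathcal W$ put
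$$G_w(h)=\Big(\min\Big\{1,\ 2\!\int w''dh-\|w\|_h^2,\ 2-\|w\|_h^2,\ \frac{2\Lambda}H\min_{\operatorname{supp}w}h-1\Big\}\Big)_+ .$$
The *resolved dissipation* is $\mathcal D(h)=\sup_{w\in\mathcal W}G_w(h)$. It plays the role of $\int h^3(\partial_x^3h)^2$.

**Corollary 5.2.** $\ \mathbb E_f[\mathcal D\,1_{\mathcal R}]\le(1+o(1))\,\mathcal I(f)+4\Lambda^{-2}$.

*Proof.* Where $G_w>0$, we have $\|w\|_h^2\le2$, and $h\ge H/(2\Lambda)$ on $\operatorname{supp}w$. Hence the wall term vanishes there, and $\operatorname{Lip}(G_w)\le C\Lambda^2/H$.

Fix the number of knots and the knot intervals on which $w$ vanishes. The remaining parameters range over a set of dimension $O(\Lambda)$ and diameter $\beta^{O(1)}$. For $h\in\mathcal R$, the function $G_w(h)$ is Hölder continuous in them with constant $\beta^{O(1)}$. So there is a subfamily of $e^{O(\Lambda^2)}$ fluxes that realizes $\mathcal D$ on $\mathcal R$ up to $\Lambda^{-2}$. Apply Lemma 5.1 to it with $\eta=\Lambda^{-2}$. $\square$

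## 6. Depinning of the contact line

The fluxes in $\mathcal W$ do not reach the substrate, so $\mathcal D$ does not see a pinned wedge. We now show that $\mathcal I$ does.

We say that $h$ has a *ramp* to the right with parameters $(a,r,\vartheta)$ if
$$\min_{[a-2r,a]}h\ge\tfrac13\vartheta r,\qquad h(a)\le\vartheta r,\qquad h(a-r)-h(a)\ge\vartheta r,\qquad h(a-2r)-h(a-r)\le\vartheta r .$$
We call $\vartheta$ its slope and $\vartheta r$ its height. In an *$\varepsilon$-ramp* each inequality may fail by $\varepsilon\vartheta r$. Ramps to the left are mirror images. We also set
$$\vartheta_*(h)=\sup\Big\{\frac{h(x)-h(x')}{|x-x'|}:\ h(x)\ge2h(x')\ge H\Big\},$$
with $\vartheta_*=0$ if there is no such pair.

If $\vartheta_*>0$, then $h$ has a ramp of slope $\vartheta_*$ and height at least $H/2$. Indeed, take a maximizing pair, say $x'=a$ and $x=a-r$. We may assume $h(x)\le4h(x')$, since otherwise we can split the chord at a point of height $2h(x')$. By maximality, $h\ge h(a)$ on $[a-2r,a]$ and $h(a-2r)-h(a)\le2\vartheta_*r$. The four inequalities follow.

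**Proposition 6.1.** *(a) There are $A_0$ and $C$ such that for all $A\ge A_0$,*
$$\mathbb P_f\big(\mathcal R\cap\{A\le\vartheta_*\le2A\}\big)\le CA^{-5}\Lambda\,\mathcal I(f)+e^{-\Lambda^2}.$$

*(b) For each $j\in\mathbb N$ there are $\varepsilon_j>0$ and $C_j$ with the following property. Let $\mathcal B_j$ be the event that $h$ has an $\varepsilon_j$-ramp with slope in $[\theta_e+1/j,\,j]$ and height in $[H/8,H]$. Then, for $\beta$ large depending on $j$,*
$$\mathbb P_f(\mathcal R\cap\mathcal B_j)\le C_j\,(\log N)\,\mathcal I(f)+e^{-\Lambda^2}.$$

*Proof.* On $\mathcal R$ we have $\vartheta_*\le\beta^{C}$, so in (a) we may assume $A\le\beta^C$. In (b) we set $A=1$ and let constants depend on $j$.

*Step 1: Setup.* We measure $x$ in units of $1/(\beta A^2)$ and $h$ in units of $1/(\beta A)$. This divides slopes by $A$, replaces $\beta$ by $1$, and replaces $W$ by $U=A^{-2}W(\cdot/A)$.

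Put $\sigma=\frac12$ in case (a) and $\sigma=\theta_e+\frac1{2j}$ in case (b). Fix parameters $(0,r,\vartheta)$ of a ramp to the right in the relevant range. Then $r\ge cN^2$ and $c\le\vartheta-\sigma\le C$. We choose constants $K,L$ large and $\kappa,\varepsilon$ small, in this order. For a mesh size $\ell=2^{-m}$ we shall construct a flux such that, whenever $h$ has a $3\varepsilon$-ramp with these parameters,
$$\operatorname{div}w\ge1-\mathrm{err}_\ell,\qquad\|w\|_h^2\le C\log r,\qquad\|V\|_\infty\le C.\tag{6.1}$$
Here $\mathrm{err}_\ell\ge0$ tends to zero in $L^1(\nu)$ as $\ell\to0$.

Slide two lines under the graph until they touch it, and let $X$ and $Y$ be their intercepts:
$$X=\min_{x\ge0}\Big(x+\frac{h(x)}\sigma\Big),\qquad Y=\min_{x\ge0}\Big(x+\frac{h(x)}\kappa\Big).$$
The minima are taken over half a period. We have $X\le Y$, $X\le Cr$ and
$$h(x)\ge\max\{\sigma(X-x),\,\kappa(Y-x)\}\quad\text{for }x\ge0.\tag{6.2}$$
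Almost everywhere, the derivative of $X$ in a direction $e$ is the value of $e/\sigma$ at a touching point, and likewise for $Y$.

For $y\in\ell\mathbb N_0$, let $e_y$ equal $1$ on $[0,y]$ and decrease linearly to $0$ on $[y,y+\ell]$. Our fields have the form $V=\sum_y\ell c_ye_y$. They are nonnegative on $x\ge0$ and vanish beyond $X+K+L+1$. We extend each of them to $[-2r,0]$ by linear interpolation of the values $0,-\alpha,V(0)$ at $-2r,-r,0$, where $\alpha\ge0$ makes the integral of $V$ vanish. Then $w$ is the primitive of $-V$ with the same support. This support is shorter than half a period: in case (a), a ramp of mass at most one has $r\le CA^{-1/2}$ in the original units.

The coefficients $c_y$ depend only on $h$ on $x\ge0$, so the extension contributes nothing to the trace. It contributes nothing to the wall term either, because $h$ is outside the range of $U$ on the ramp. Since $\alpha\le C\|V\|_{L^\infty(x\ge0)}$, its contribution to the capillary term is
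$$(V(0)+\alpha)\frac{h(-r)-h(0)}r-\alpha\,\frac{h(-2r)-h(-r)}r\ \ge\ \vartheta V(0)-C\varepsilon\|V\|_{L^\infty(x\ge0)}.\tag{6.3}$$
The rest of the capillary term is $\sum_yc_y(h(y+\ell)-h(y))$.

Finally, put $\chi_y=\min\{1,((Y-y)/\ell-2)_+\}$. Our coefficients vanish when $\chi_y=0$, so (6.2) gives the support condition.

*Step 2: Lifting the corner.* Let $g(x)=h(x)+\sigma x$, whose minimum is $\sigma X$. For $\lambda$ uniformly distributed in $[0,\sqrt K]$, let $z_\lambda$ be the first point $x\ge0$ at which $g\le\sigma X+\lambda$. Then $z_\lambda<X$. Define
$$q(y)=\operatorname{Prob}(z_\lambda\le y<z_\lambda+K)=\frac{\tilde m(y-K)-\tilde m(y)}{\sqrt K},$$
where $\tilde m(y)=\min\{\min_{[0,y]}g,\ \sigma X+\sqrt K\}$ and the minimum over the empty set is $+\infty$. Let $V_1$ have the coefficients $c_y=q(y)\chi_y$. Write $y_\lambda=\min\{Y,z_\lambda+K\}$, and let $\langle\cdot\rangle$ denote the average over $\lambda$.

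As $\ell\to0$ we have $V_1(0)\to\langle y_\lambda-z_\lambda\rangle\le K$. The capillary sum converges to
$$\langle h(y_\lambda)-h(z_\lambda)\rangle\ge-\sqrt K-\sigma\langle y_\lambda-z_\lambda\rangle .$$

We turn to the trace. In the direction $e_y$, the minima of $g$ over $[0,y]$ and $[0,y-K]$ increase at rate $1$, while $\sigma X$ increases at a rate in $[0,1]$. Hence $\partial_{e_y}q(y)$ vanishes unless $z_{\sqrt K}\le y<z_{\sqrt K}+K$, and it is always at least $-K^{-1/2}$. These derivatives contribute at least $-\sqrt K$ in the limit.

The derivatives of the $\chi_y$ contribute a nonnegative amount. Since $\min h>0$, the touching point of $Y$ lies to the left of $Y-3\ell$ for small $\ell$. So in the limit this amount is at least $\kappa^{-1}\operatorname{Prob}(Y<z_\lambda+K)$.

If $\kappa^{-1}\ge(\vartheta-\sigma)K$, then for every $\lambda$,
$$(\vartheta-\sigma)(y_\lambda-z_\lambda)+\kappa^{-1}1_{Y<z_\lambda+K}\ge(\vartheta-\sigma)K .$$
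Together with (6.3) this gives
$$\liminf_{\ell\to0}\operatorname{div}w_1\ge(\vartheta-\sigma)K-2\sqrt K-CK\varepsilon-K\int_0^{Y\wedge(X+K)}|U'(h)|\,dx.\tag{6.4}$$
We fix $K$ so that $(\vartheta-\sigma)K-2\sqrt K\ge4$.

In case (a), (6.2) bounds the last term of (6.4) by $CK(K+A)A^{-3}$, which is at most $1$ for $A\ge A_0$. In this case we take $w=w_1$.

*Step 3: Compensating the wall term in case (b).* Now $U=W$. Because $\sigma>\theta_e$, Sturm's theory shows that the solution of
$$\psi''=(2W+\sigma^2)\psi$$
with $\psi(0)=0$ and $\psi'(0)=1$ is positive on $(0,\infty)$ and grows like $e^{\sigma z}$. We increase $\psi(0)$ slightly and obtain a solution with $\psi\asymp e^{\sigma z}$ on $[0,\infty)$. Put
$$B=\frac{\psi'}\psi,\qquad\phi(z)=\frac{1+2\int_0^z\psi}{\psi(z)^2},\qquad\Phi(z)=\int_z^\infty\phi .$$
Then
$$\tfrac12B''+BB'=W',\qquad\tfrac12\phi'+B\phi=1/\psi.\tag{6.5}$$
The functions $\phi$, $\Phi$ and $1/\psi$ are comparable to $e^{-\sigma z}$. Moreover $B\to\sigma$ at infinity, and $|B'|\le Ce^{-2\sigma z}$.

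Let $k(y)=\min\{1,(1-(y-X-K)/L)_+^2\}$. Define $V_2$ recursively from right to left by
$$c_y=B'(h(y+\ell))\,V_2(y+\ell)+k(y)\,\chi_y\,\phi(h(y+\ell)).$$
As $\ell\to0$,
$$V_2(x)\to\int_x^Yk(y)\,\phi(h(y))\exp\Big(\int_x^yB'(h)\Big)dy\qquad(0\le x\le Y).$$
By (6.2), $\int_0^{X+K+L}(|B'|+\phi)(h)\le C(K+L)$. Hence $0\le V_2\le C_{K,L}\min\{1,(Y-x)_+\}$ on $x\ge0$.

Apart from $X$ and $Y$, the coefficient $c_y$ depends only on values of $h$ at points where $e_y$ vanishes. The trace is therefore the derivative of $X$ in the direction $\partial_XV_2$, plus that of $Y$ in the direction $\partial_YV_2$. Both are nonnegative. In the limit the second is at least
$$\kappa^{-1}e^{-C(K+L)}\,k(Y)\,\phi(h(Y)),$$
which exceeds $k(Y)\Phi(h(Y))$ if $\kappa$ is small.

The capillary sum is an Itô sum, read from right to left. Almost every $h$ has quadratic variation $dx$ along our grids. We may therefore expand the increments of $B(h)V_2$ and $k\chi\,\Phi(h)$ to second order, path by path, as in [8]. By (6.5), the capillary sum and the wall term together converge to
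$$-B(h(0))V_2(0)+\Phi(h(0))+\int_0^Y\Big(\frac k{\psi(h)}-|k'|\,\Phi(h)\Big)dx-k(Y)\Phi(h(Y)).$$
The first term is compensated by (6.3), since $B(h(0))=\sigma+o(1)<\vartheta$. The last term is compensated by the trace. On the interval of length $L$ where $k'\ne0$ we have $|k'|=2\sqrt k/L$, so that $|k'|\Phi\le k/(2\psi)+CL^{-2}$. Consequently
$$\liminf_{\ell\to0}\operatorname{div}w_2\ge\frac12\int_0^{Y\wedge(X+K)}\frac{dx}{\psi(h)}-\frac CL-C_{K,L}\,\varepsilon .$$
Since $|W'|\le C_1/\psi$, the flux $w=w_1+2C_1Kw_2$ has $\liminf\operatorname{div}w\ge1$ for $L$ large and $\varepsilon$ small.

*Step 4: Conclusion.* In both cases, the negative part of $\operatorname{div}w$ is bounded by $C_r(1+\|h\|_\infty+\sum_y(h(y+\ell)-h(y))^2)$. This is bounded in $L^2(\nu)$ uniformly in $\ell$, and the first claim in (6.1) follows.

On $x\ge0$ we have $|w|\le C(X+K+L+1-x)_+$ and $|w|\le C(Y-x)_+^2$. By (6.2), the region $0\le x\le X-1$ contributes $C\log r$ to $\|w\|_h^2$, and the region $x\ge X-1$ contributes $C$. On the ramp, $|w|\le Cr$ and $h\ge cr$. This proves (6.1).

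We return to the original units. Put $\mathsf L=C\Lambda$ in case (a) and $\mathsf L=C\log N$ in case (b), so that $\mathsf L$ dominates the bound $C\log r$ of (6.1). Multiplying $V$ by $A^4/\mathsf L$, we obtain a flux with $\|V\|_\infty\le CA^4/\mathsf L$ and
$$2\operatorname{div}w-\|w\|_h^2\ge A^5/\mathsf L=:2\eta,$$
up to an error that vanishes as $\ell\to0$.

There is a set of $\beta^{O(1)}$ parameters such that every relevant $\varepsilon$-ramp of a film in $\mathcal R$ is a $2\varepsilon$-ramp with parameters in this set. To each of them we attach a function $G_i\le2\eta$ that equals $2\eta$ on $2\varepsilon$-ramps, vanishes outside $3\varepsilon$-ramps, and has Lipschitz constant $C\eta/H$. Then $\|V^i\|_\infty\operatorname{Lip}(G_j)\le C\beta\eta^2/N^2$. Apply Lemma 5.1 and let $\ell\to0$. $\square$

Since $\log N=o(\Lambda)$, we can choose $j_\beta\to\infty$ so slowly that $\mathcal B=\bigcup_{j\le j_\beta}\mathcal B_j$ satisfies
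$$\mathbb P_f(\mathcal R\cap\mathcal B)\le o(1)\big(1+\Lambda\,\mathcal I(f)\big).\tag{6.6}$$

## 7. The slope of the wedge

This section is deterministic. We consider $\beta_n\to\infty$ and $h_n\in\mathcal M\setminus\mathcal B$ such that
$$h_n\to u\text{ uniformly},\qquad\min u=0,\qquad\vartheta_*(h_n)\le A,\qquad\Lambda\,\mathcal D(h_n)\to D<\infty .\tag{7.1}$$
We pass to subsequences without mention and often omit the index $n$.

**Lemma 7.1.** *Let $\lambda_n=h_n(x_n)\ge H$ and $u_n(x)=h_n(x_n+\lambda_nx)/\lambda_n$. There is a concave polynomial $P$ of degree at most two such that $u_n\to P$ locally uniformly on the component of $\{P>0\}$ that contains $0$.*

*Proof.* The bound on $\vartheta_*$ gives $\frac12\le u_n\le2$ on $I_0=[-\frac1{2A},\frac1{2A}]$. Let $I_n\supset I_0$ be intervals of bounded length on which $u_n\ge c$. They are shorter than a period, because $\min u=0$.

Take four points of $I_n$ at mutual distances bounded below. As $w\in\mathcal W$ we use $\pm\delta\lambda_n$ times the quadratic B-spline with the corresponding knots. Then $\int w''dh$ is a multiple, of order $\delta$, of the third divided difference of $u_n$, while $\|w\|_h^2\le C\delta^2$. Since $\mathcal D\to0$ and $\delta$ is arbitrary, these divided differences tend to zero uniformly.

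Now fix four points in $I_0$. Every point of $I_n$ is well separated from three of them. Hence $u_n-P\to0$ uniformly on $I_n$ for some polynomial $P$ of degree at most two.

Let $I\supset I_0$ be a compact interval on which $P>0$. Apply the above to the component $I_n\ni0$ of $I\cap\{u_n\ge\frac12\min_IP\}$. It follows that $I_n=I$ for large $n$. Finally, a strictly convex $P$ would produce chords that violate $\vartheta_*\le A$. $\square$

For $s\in[0,1]$, let $\Theta^\pm(h,s)$ be the supremum of $\theta_e$ and of the slopes of all descents to the right ($+$) or left ($-$) from heights in $[H,\beta^{s-1}]$. It is nondecreasing in $s$, and $\Theta^\pm(h,0)=\theta_e$.

**Proposition 7.2.** *Under (7.1), $\Theta^\pm(h_n,s)$ converges for every $s$ to a continuous function $\Theta^\pm(s)$. The functions $y_\pm=(\Theta^\pm)^{5/2}$ belong to $H^1(0,1)$, and*
$$\frac4{25}\sum_\pm\int_0^1(y_\pm')^2\,ds\le D,\qquad\Theta^\pm(1)\ge\bar\theta(\rho)\quad\text{for }\rho=\tfrac12|\{u>0\}| .$$

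*Proof.* Pointwise convergence is Helly's theorem.

*Step 1: Following a descent.* Starting from a point $x_0$, let $[x_i,x_{i+1}]$ be successive descents to the right, with slopes $\vartheta_i$. Suppose that $h(x_i)\ge H$ and $\vartheta_i\ge c>0$. The polynomial of Lemma 7.1 at $x_i$ then takes the value $\frac12$ to the right of $0$. By concavity it decreases to zero from there on. Since this applies to every sequence of such points, the following statements hold uniformly.

- The next descent exists, and $\vartheta_{i+1}\ge\vartheta_i-o(1)$.
- On $[x_i,x_{i+1}]$, the film is at least $1-o(1)$ times its chord.
- At every point of $[x_{i+1},x_{i+2}]$, the limit polynomial has negative derivative.
- The triple $(x_{i+2},\,x_{i+2}-x_{i+1},\,\vartheta_{i+1})$ is an $o(1)$-ramp of bounded slope and of height $h(x_i)/4$.

Because $h_n\notin\mathcal B$, the first and last statements show that all descents from heights in $[H,2H]$ have slope at most $\theta_e+o(1)$.

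*Step 2: The dissipation of one wedge.* Let $s'<s$ and $\Theta^+(s')<\vartheta'<\vartheta<\Theta^+(s)$. Choose a descent from a height in $[H,\beta^{s-1}]$ with $\vartheta_0>\vartheta$, and follow it. Let $l$ be the first index with $\vartheta_l<\vartheta'$. By Step 1 and the definition of $\Theta^+(s')$, this index exists, $l\to\infty$, and $h(x_l)\ge\max\{H,\beta^{s'-1}/2\}$.

Let $V=-w'$ be piecewise linear with the values $0,-\alpha,1,1,0$ at $x_1,x_2,x_3,x_l,x_{l+1}$, where $\alpha$ makes $\int V=0$. All slopes involved lie in $[\vartheta'/2,A]$, so $\alpha$ is bounded. Therefore
$$\int w''dh=\alpha(\vartheta_2-\vartheta_1)+\vartheta_2-\vartheta_l\ge\vartheta-\vartheta'-o(1).$$
On $[x_3,x_l]$ we have $w\le x_{l+1}-x$ and $h\ge(1-o(1))\big(h(x_l)+\vartheta'(x_l-x)\big)$. The remaining intervals contribute $O(1)$ to $\|w\|_h^2$. Hence
$$\|w\|_h^2\le(1+o(1))\,\vartheta'^{-3}\log\frac{h(x_0)}{h(x_l)}+O(1)\le(1+o(1))\,\vartheta'^{-3}(s-s')\Lambda .$$
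The optimal multiple of $w$ is of order $1/\Lambda$ and belongs to $\mathcal W$. It shows that $D\ge\vartheta'^3(\vartheta-\vartheta')^2/(s-s')$.

*Step 3: Summation.* Taking $\vartheta'$ halfway between $\Theta^\pm(s')$ and $\Theta^\pm(s)$, we see that $\Theta^\pm$ is continuous.

Fluxes that belong to disjoint intervals $[s',s]$ have disjoint supports, since they live at different heights. So do fluxes of opposite orientation, by the third statement of Step 1. Finitely many of them can thus be added. By continuity we may close the gaps between the intervals, and we obtain for every partition of $[0,1]$
$$\sum_\pm\sum_i\Theta^\pm(s_{i-1})^3\,\frac{(\Theta^\pm(s_i)-\Theta^\pm(s_{i-1}))^2}{s_i-s_{i-1}}\le D .$$
It follows that $\Theta^\pm$ is locally $H^1$ where it is positive, and that $\sum_\pm\int(\Theta^\pm)^3(\partial_s\Theta^\pm)^2\le D$. This is the first claim.

*Step 4: The top.* By Lemma 7.1, $u$ is a union of parabolic caps, with half-widths $\rho_i$ and contact angles $\theta_i$. Descents near their edges show that $\theta_i\le\Theta^\pm(1)$. Thus $1=\frac23\sum\theta_i\rho_i^2\le\frac23\Theta^\pm(1)\rho^2$. $\square$

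## 8. Introducing a fictitious wetting energy

We write $v=\dot R(\tau)$, which is bounded below on $[0,T]$, and $\bar\theta=\bar\theta(R(\tau))$. Let $\theta=\theta(\tau,s)$ be as in Theorem 4.1, so that $\theta(\tau,1)=\bar\theta$. Put
$$S(s)=\tfrac12(\theta^2-\theta_e^2),\qquad\bar S=S(1).$$
The function $S$ is concave. Its derivative $S'=v/\theta$ satisfies $c\le S'\le Cs^{-1/3}$ and $|\partial_\tau S'|\le CS'$.

We distribute the energy $\bar S$ over the logarithmic scales of the mass. With $\Lambda'=2\Lambda-6\log N$, define for $Z\ge0$
$$\mathsf s(Z)=\min\Big\{1,\frac{1+\log(1+Z/H^2)}{\Lambda'}\Big\},\qquad\Sigma(Z)=S(\mathsf s(Z))-S(\mathsf s(0)).$$
The function $\Sigma$ is concave and Lipschitz, and it is constant for $Z\ge N^{-2}$.

To fix the position of the drop we use the periodic weight $\omega=e^{k(|x|-R(\tau))}$, $|x|\le\frac12$. Let
$$\mathcal G(\tau)=E(\bar h_R)+\bar S\int_{-R}^R\omega\,dx .$$
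We choose a constant $F_*\ge\mathcal G+1$ that does not depend on $k>0$. Then we choose $k$ so large that $S(\frac15)\int_{\mathbb T}\omega\ge2F_*$ on $[0,T]$.

For an interval $I\subset\mathbb R$ of length at most one and $x\in I$, let $Z(x)$ be the smaller of the masses of $h$ between $x$ and the two endpoints. Define
$$F_I=\int_I\omega\,\Sigma(Z)\,dx+\frac\beta N\Big(1-\int_Ih\Big),\qquad F=F_\tau(h)=\min\Big\{F_*,\ \min_IF_I\Big\}.$$
The second term of $F_I$ allows a layer of thermal thickness to be left outside at negligible cost.

Suppose that $F<F_*$ and let $I$ be optimal. For $s\in[1/\Lambda',1]$, let $x_\pm(s)$ be the first point, coming from the right ($+$) or left ($-$) endpoint, at which $\mathsf s(Z)=s$. Let $\vartheta_\pm(s)$ be the value of $h^2/(2(Z+H^2))$ at this point. For a straight wedge and $Z\gg H^2$, this is essentially its slope.

**Lemma 8.1.** *The function $F$ is Lipschitz in $\tau$ and belongs to the domain of the form. Almost everywhere on $\{F=F_*\}$ we have $\Gamma(F)=\partial_\tau F=0$. Almost everywhere on $\{F<F_*\}$,*
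$$\Lambda\Gamma(F)=\frac{2\Lambda}{\Lambda'}\sum_\pm\int_{1/\Lambda'}^1\omega(x_\pm)^2S'^2\,\vartheta_\pm\,ds,\qquad\partial_\tau F=\int_{1/\Lambda'}^1\int_{x_-}^{x_+}\partial_\tau(S'\omega)\,dx\,ds.\tag{8.1}$$
*If $F<F_*$, there is at each end of $I$ a point with $Z\le16H^2$ and $h\le H/2$. Moreover $\vartheta_\pm\le C(1+\vartheta_*)$.*

*Proof.* For each end of $I$, let $J(t)$ be the integral of $\omega\Sigma'(Z)$ over the points at this end with $Z<t$. Shrinking $I$ shows that $J(\infty)\le\beta/N$.

We claim that $|I|<1$. For $Z\ge\beta^{-3/2}$ we have $\Sigma\ge S(\frac15)$. If $|I|=1$, then by the choice of $k$ the set $\{Z\le\beta^{-3/2}\}$ carries half of the integral of $\omega$. On this set $\Sigma'\ge c\beta^{3/2}/\Lambda$, which contradicts $J(\infty)\le\beta/N$. So $I$ can also be enlarged, and $J(\infty)=\beta/N$ at both ends.

Now remove a mass $t\le\frac14$ from one end. For $Z\ge t$, concavity gives $\Sigma(Z)-\Sigma(Z-t)\ge t\Sigma'(Z)$. Optimality thus yields
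$$\int_{Z<t}\omega\Sigma+t\big(J(\infty)-J(t)\big)\le t\beta/N,\qquad\text{that is,}\qquad\int_{Z<t}\omega\Sigma\le tJ(t).$$
By concavity of $S$, we have $\Sigma\ge\Sigma'\,(Z+H^2)\log(1+Z/H^2)$. With $t=2^{i+1}H^2$ we get $J(t)-J(t/2)\le\frac3iJ(t)$. We iterate this over $4\le i\le C\Lambda$, until $J(t)=J(\infty)$, and find
$$J(16H^2)\ge c\Lambda^{-3}\beta/N .$$
Since $\Sigma'\le C/H^2$, the set $\{Z<16H^2\}$ has length at least $c\Lambda^{-3}H^2\beta/N$. Its mass is $16H^2$, so it contains a point with $h\le C\Lambda^3N/\beta\le H/2$.

If $h(x_\pm)\ge H$, the film halves its height between $x_\pm$ and this point. This takes a mass of at least $h(x_\pm)^2/(4\vartheta_*)$. Hence $h(x_\pm)^2\le4\vartheta_*(Z+16H^2)$, which bounds $\vartheta_\pm$.

Finally, parametrize $I$ by the values at its endpoints of the primitive of $h$, normalized to have mean zero on $[0,1]$. For fixed parameters, $F_I$ is Lipschitz in $\tau$ and Lipschitz in $h$ with respect to the $H^{-1}$ norm. The same is then true of $F$. Approximation by finitely many Fourier modes shows that $F$ lies in the domain. Wherever a directional derivative of $F$ exists, it agrees with that of the optimal $F_I$.

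Thus $\nabla F=\pm\omega\Sigma'(Z)$ at the two ends of $I$, and $\nabla F=0$ elsewhere. No constant has to be subtracted, because $J(\infty)$ is the same at both ends. The substitutions $|dZ|=h\,dx$ and $s=\mathsf s(Z)$ give (8.1). $\square$

From now on $\Gamma(F)$ and $\partial_\tau F$ denote these expressions. We define the *excess* by
$$\mathcal E(\tau,h)=\Psi(h)+F_\tau(h)-\mathcal G(\tau).$$
It satisfies $\mathcal E\ge-C$ everywhere, and $\mathcal E\ge1$ on $\{F=F_*\}$.

Consider sequences $\beta_n\to\infty$, $\tau_n\to\tau$ and $h_n$ with $F<F_*$ and $\mathcal E$ bounded. By Lemma 3.1 and Helly's theorem we may assume that $h_n\to u$ uniformly and that $x_\pm(s)$ converges for all $s\in(0,1]$. We denote the limits again by $x_\pm(s)$ and put $a_\pm=x_\pm(1)$. After a shift by an integer, $|a_++a_-|\le1$. The deviation of the contact points and the size of the foot ahead of them are measured by
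$$d_\pm=\pm a_\pm-R,\qquad\varphi=\sum_\pm\int_0^1S'\,|x_\pm(s)-a_\pm|\,ds .$$

**Lemma 8.2.** *The function $u$ vanishes outside $[a_-,a_+]$, we have $a_+-a_-\le1-c$, and*
$$\liminf\mathcal E\ge c\,(d_+^2+d_-^2+\varphi).$$
*Moreover $\liminf\mathcal E>0$ unless $u=\bar h_{R(\tau)}$.*

*Proof.* The mass of $h_n$ outside $[x_-(1),x_+(1)]$ is at most $2N^{-2}+F_*N/\beta$, which tends to zero. Next,
$$F\ge\int_{1/\Lambda'}^1S'\int_{x_-}^{x_+}\omega\,dx\,ds,\qquad\text{so that}\qquad\liminf F\ge\bar S\int_{a_-}^{a_+}\omega+c\varphi .$$
By the choice of $k$, this forces $R_1:=\frac12(a_+-a_-)\le\frac12-c$.

Let $\rho=\frac12|\{u>0\}|\le R_1$. By rearrangement, $E(u)\ge E(\bar h_\rho)$. We may assume $\rho\ge c$, since otherwise $E(u)$ is so large that the claims are trivial. The weight $\omega$ increases with the distance from $\mathbb Z$ at a rate bounded below. Hence
$$\int_{a_-}^{a_+}\omega\ge\int_{-\rho}^\rho\omega+c(R_1-\rho)+c(a_++a_-)^2 .$$
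The function $\rho\mapsto E(\bar h_\rho)+\bar S\int_{-\rho}^\rho\omega$ is uniformly convex. Its derivative at $R$ is $-\bar\theta^2+\theta_e^2+2\bar S=0$, and its value there is $\mathcal G$. This proves the inequality.

If $\liminf\mathcal E=0$, then $u$ is supported in $[-R,R]$ and has the least possible Dirichlet energy. So $u=\bar h_R$. $\square$

We come to the central inequality. Let
$$Q=\frac\Lambda2\Gamma(F)+\partial_\tau F-\dot{\mathcal G},\qquad\mathcal V=\min\Big\{1,\sum_\pm\int_0^1|\Theta^\pm(h,s)-\theta(\tau,s)|\,ds\Big\}.$$
By Lemma 8.1,
$$|Q|\le C(1+\vartheta_*)\qquad\text{and}\qquad|Q|\le C\beta^2\|h\|_\infty^2 .\tag{8.2}$$

**Proposition 8.3.** *There are constants $c,C$ such that for every $A$,*
$$Q+c\,\mathcal V^2\le\frac\Lambda2\mathcal D+C\mathcal E+o(1),$$
*uniformly in $\tau\le T$ and in $h\in\mathcal M\setminus\mathcal B$ with $\vartheta_*(h)\le A$.*

*Proof.* We argue along a sequence. On $\{F=F_*\}$ the claim is clear. By (8.2) we may also assume that $\Lambda\mathcal D$ and $\mathcal E$ are bounded. Then Lemma 8.2 and Proposition 7.2 apply.

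*Step 1: For $0<s<1$ we have $\limsup\vartheta_\pm(s)\le\Theta^\pm(s)$.* Suppose that $\vartheta_+(s)\to\vartheta>0$. Then $h(x_+(s))=\beta^{s-1+o(1)}$. Let $P$ be the polynomial of Lemma 7.1 at this point.

By Lemma 8.1, the film drops below $H/2$ before the right endpoint of $I$. Therefore $P$ has a first positive zero $\zeta$, and $\int_0^\zeta P\le1/(2\vartheta)$. By concavity $P(x)\ge1-|P'(\zeta)|x$ on $[0,\zeta]$, so that $\int_0^\zeta P\ge1/(2|P'(\zeta)|)$. Thus $|P'(\zeta)|\ge\vartheta$. Descents close to $\zeta$ now show that $\Theta^+(s+\delta)\ge\vartheta$ for every $\delta>0$, and $\Theta^+$ is continuous.

Since $\vartheta_\pm$ is bounded and $S'^2$ is integrable, Fatou's lemma and (8.1) give
$$\limsup\Lambda\Gamma(F)\le\sum_\pm\int_0^1\omega(x_\pm)^2S'^2\,\Theta^\pm\,ds.\tag{8.3}$$

*Step 2: Optimality of the Voinov profile.* We omit the index $\pm$. Let $y_0=\theta^{5/2}$ and $\Delta=\|y'-y_0'\|_{L^2(0,1)}$. Since $y(0)=y_0(0)$ and $\theta^3\ge cs$,
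$$|\Theta-\theta|\le\theta^{-3/2}|y-y_0|\le C\Delta.\tag{8.4}$$
From $\theta^2\partial_s\theta=v$ we compute
$$y_0'=\tfrac52v\theta^{-1/2},\qquad\tfrac4{25}y_0'^2=S'^2\theta,\qquad\tfrac8{25}y_0''=-\tfrac25S'^2\theta^{-3/2}.$$
We expand $y'^2$ around $y_0'$, integrate by parts, and use the concavity inequality $\Theta\le\theta+\frac25\theta^{-3/2}(y-y_0)$. The result is
$$\frac4{25}\int y'^2\ge\int S'^2\Theta+\frac45v\bar\theta^{-1/2}\big(y(1)-\bar\theta^{5/2}\big)+\frac4{25}\Delta^2 .$$

By Proposition 7.2, $y_\pm(1)\ge\bar\theta(R_1)^{5/2}$, where $R_1=R+\frac12(d_++d_-)$. The function $R\mapsto\bar\theta(R)^{5/2}$ is convex, and $\partial_\tau\bar S=v\,\bar\theta\,\bar\theta'(R)$. Summing over both sides we get
$$\frac D2\ge\frac12\sum_\pm\int S'^2\Theta^\pm+(d_++d_-)\,\partial_\tau\bar S+\frac2{25}\sum_\pm\Delta_\pm^2.\tag{8.5}$$

*Step 3: The weight.* We have
$$\omega(x_\pm)^2\le1+2kd_\pm+Cd_\pm^2+C|x_\pm-a_\pm| .$$
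Moreover $\int S'^2\theta=v\bar S$ and $\int S'^2\theta\,|x_\pm-a_\pm|\le v\varphi$. Splitting the integral at $s=\varphi^{3/2}$ and using $S'\le Cs^{-1/3}$, we also find $\int S'^2|x_\pm-a_\pm|\le C\sqrt\varphi$. By (8.4), therefore,
$$\int\big(\omega(x_\pm)^2-1\big)S'^2\Theta^\pm\le2kv\bar S\,d_\pm+C(d_\pm^2+\varphi)+C\Delta_\pm\big(|d_\pm|+\sqrt\varphi\big).\tag{8.6}$$

*Step 4: The time derivative.* Since $R$ is a critical point of the convex function in Lemma 8.2, $\dot{\mathcal G}=\int_{-R}^R\partial_\tau(\bar S\omega)$. At $x=\pm R$ the integrand equals $\partial_\tau\bar S-kv\bar S$. So (8.1) yields
$$\lim\big(\partial_\tau F-\dot{\mathcal G}\big)\le(\partial_\tau\bar S-kv\bar S)(d_++d_-)+C(d_+^2+d_-^2+\varphi).\tag{8.7}$$

We combine (8.3), (8.5), (8.6) and (8.7). The terms linear in $d_\pm$ cancel, and Young's inequality leaves
$$\limsup Q\le\frac D2-\frac1{25}\sum_\pm\Delta_\pm^2+C(d_+^2+d_-^2+\varphi).$$
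None of the constants depends on $A$. The claim follows from (8.4) and Lemma 8.2. $\square$

## 9. Proof of the spreading law

For each $\beta$, we can truncate $f_0$ from above and below and renormalize it. This changes the free energy, the expected outer mass and the law by as little as we wish, and the semigroup contracts total variation. We may thus assume that $f_0$ is bounded above and away from zero.

Write $f=f_{\Lambda\tau}$ and $\mathcal I=\mathcal I(f)$. By (3.2), (4.1) and Lemma 3.1,
$$\int_0^T\Lambda\mathcal I\,d\tau\le C,\qquad\mathbb E_f[h]^2\le C.\tag{9.1}$$
We monitor
$$\mathsf E(\tau)=\mathcal F(f)+\mathbb E_fF_\tau-\mathcal G(\tau).$$
The choice $I=[-R_0,R_0]$ and (4.1) show that $\mathsf E(0)\le o(1)$. Lemmas 3.1 and 8.2 give $\mathsf E\ge\mathbb E_f\mathcal E-o(1)\ge-o(1)$. By (3.2),
$$\frac{d\mathsf E}{d\tau}\le-\frac\Lambda2\mathcal I+\mathbb E_fQ .$$

Fix $A\ge A_0$. On the event $\mathcal R\cap\{\vartheta_*\le A\}\setminus\mathcal B$ we use Proposition 8.3. On its complement we use (8.2) and the bound $C\mathcal E-c\mathcal V^2\ge-C'$, distinguishing three cases.

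- The event $\mathcal R\cap\{\vartheta_*>A\}$ contributes at most $CA^{-4}\Lambda\mathcal I+o(1)$. This follows from Proposition 6.1(a) by summing over dyadic slopes up to $\beta^C$.
- The event $\mathcal R\cap\mathcal B\cap\{\vartheta_*\le A\}$ contributes $o(1)(1+\Lambda\mathcal I)$, by (6.6).
- The complement of $\mathcal R$ contributes $O(\beta^{-2})$. Indeed, positivity and $\int h=1$ imply $\|h\|_\infty^2\le C(1+[h]^{8/5})$, and we apply (9.1).

By Corollary 5.2, the expectation of $\frac\Lambda2\mathcal D1_{\mathcal R}$ cancels against $-\frac\Lambda2\mathcal I$, up to $o(1)(1+\Lambda\mathcal I)$. We arrive at
$$\frac{d\mathsf E}{d\tau}+c\,\mathbb E_f\mathcal V^2\le C\mathsf E+\big(CA^{-4}+o(1)\big)\Lambda\mathcal I+o(1).$$
We apply Gronwall's lemma and (9.1), and let first $\beta$ and then $A$ tend to infinity. This yields
$$\sup_{\tau\le T}\mathbb E_f\mathcal E\le o(1),\qquad\int_0^T\mathbb E_f\mathcal V^2\,d\tau\to0 .$$

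By Lemma 8.2, $\mathcal E\ge-o(1)$ everywhere, and $\mathcal E\ge c(\varepsilon)>0$ where $\|h-\bar h_{R(\tau)}\|_\infty>\varepsilon$. This proves (i).

The functions $\Theta^\pm(h,\cdot)$ are monotone and $\theta(\tau,\cdot)$ is continuous. So the convergence $\mathcal V\to0$ implies $\Theta^\pm(h,s)\to\theta(\tau,s)$ in probability for each $s\in(0,1)$. Since $\theta(\tau,s')<\theta(\tau,s)$, the steepest descents start above the height $\beta^{s'-1}$. This proves (ii).

The last assertion of the theorem is proved in the appendix. $\square$

## Appendix A. Estimates on the Gibbs measure

The measure $\mu$ is the law of $a+\beta^{-1/2}\mathsf B$, with $a$ distributed according to Lebesgue measure, disintegrated at $\int h=1$. Given a partition of $\mathbb T$ into cells, we can therefore integrate first over independent Brownian bridges in the cells, subject to the mass constraint, and then over the nodal values.

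Rescale $x$ and $h$ by $\beta$. The integral over a cell $I$, including positivity and the potential, is then the kernel at time $\beta|I|$ of the semigroup generated by the operator in (3.1). At times $t\ge2$ this kernel is at most $Ce^{t\theta_e^2/2}$.

*Proof of Lemma 3.1.* Let $u\ge0$ be continuous with mass one. We bound the weight $\mathcal Z\nu(\|h-u\|_\infty<\delta)$. Call a cell of a fine partition *wet* if $u>0$ on its closure, and *dry* otherwise. For small $\delta$ and large $\beta$, the potential vanishes on the wet cells.

On the wet cells we drop all restrictions on the bridges. We use one of them to integrate out the mass constraint, at the price of a power of $\beta$. On the dry cells we use the kernel bound. This gives
$$\lim_{\delta\to0}\limsup_{\beta\to\infty}\frac1\beta\log\mathcal Z\nu(\|h-u\|_\infty<\delta)\le-\sum_{\rm wet}\frac{(\text{increment of }u\text{ on }I)^2}{2|I|}+\frac{\theta_e^2}2\sum_{\rm dry}|I| .$$
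As the partition is refined, the right-hand side tends to $\frac12\theta_e^2-E(u)$.

Since $W$ is bounded, Fernique's theorem for $[h]$ gives exponential tightness. Combined with the entropy inequality, it also gives the bound on $\mathbb E_f[h]^2$.

Now put $\Psi^{(i)}(h)=\min\{i,\inf_u(E(u)+i\|h-u\|_\infty)\}$. This function is bounded, continuous and at most $E$. The upper bound in Varadhan's lemma and the entropy inequality yield $\mathbb E_f\Psi^{(i)}\le\mathcal F(f)+o(1)$, uniformly in $f$. We take $\Psi=\Psi^{(i_\beta)}$ with $i_\beta\to\infty$ sufficiently slowly. Property (b) holds because $E$ is lower semicontinuous with compact sublevel sets. $\square$

*The conditioned Gibbs measure satisfies (4.1).* We need a lower bound on the weight of the conditioning event. We use two cells with endpoints $\pm R_0$. Fix a large $L$, and require $\beta h(\pm R_0)\in[1,2]$ and $0<\beta h<L$ on the outer cell. The outer mass is then at most $L/\beta$.

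The outer cell contributes at least $c_Le^{-\beta(1-2R_0)\lambda_L}$. Here $\lambda_L$ is the lowest Dirichlet eigenvalue of the operator in (3.1) on $(0,L)$, and $\lambda_L\to-\frac12\theta_e^2$ as $L\to\infty$.

The inner bridge must have mass $1-O(L/\beta)$. The Gaussian weight of this is $\exp(-\frac{3\beta}{4R_0^3}-O(\Lambda))$. Conditionally on its mass, the mean of the bridge is at least $c(\bar h_{R_0}+1/\beta)$. We require that the fluctuation be at most half of this bound in modulus. By Anderson's inequality and the Gaussian correlation inequality [19], this has probability at least
$$\operatorname{Prob}\big(|B_t|\le c'(1+t)\text{ for all }t\ge0\big)^2>0,$$
where $B$ is a Brownian motion. On this event the film is positive, and the potential acts only on a part of the inner cell of length $O(1/\beta)$.

Letting $\beta\to\infty$ and then $L\to\infty$, we obtain
$$\limsup_{\beta\to\infty}\mathcal F(f_0)\le\frac3{4R_0^3}-(1-2R_0)\frac{\theta_e^2}2+\frac{\theta_e^2}2=E(\bar h_{R_0}).\qquad\square$$
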